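# Exponential equidistribution of random walks on simple homogeneous spaces without arithmetic hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a non-compact simple Lie group and $\Lambda$ a lattice. We prove that every Zariski-dense random walk on $G/\Lambda$ with an exponential moment equidistributes exponentially fast, the only obstructions being the cusps and the finite orbits. The walk may have transcendental entries and the lattice may be non-arithmetic. There is one restriction: if $G$ is locally $\mathrm{SL}_2(\mathbb R)$, either $\Lambda$ must have algebraic traces, or the walk must be dense and algebraic. We also prove that a Zariski-dense subgroup has only finitely many finite orbits on a non-arithmetic quotient.

## 1. Introduction

Let $G$ be a connected non-compact Lie group with finite centre and simple Lie algebra $\mathfrak g$. Let $\Lambda$ be a lattice and $X=G/\Lambda$, with Haar probability measure $m_X$. Fix a right-invariant Riemannian metric $d$ on $G$, give $X$ the quotient metric, and put $|x|=d(x,e\Lambda)$. Put $\|g\|=\max(\|\mathrm{Ad}\,g\|,\|\mathrm{Ad}\,g^{-1}\|)$.

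Call a probability measure $\mu$ on $G$ *admissible* if $\int\|g\|^\delta d\mu<\infty$ for some $\delta>0$ and the group $\Gamma_\mu$ generated by its support is Zariski dense (in the real group $\mathrm{Ad}\,G$). Write $\mu^n$ for its convolution powers, and set
$$W_R=\{x\in X:\#\Gamma_\mu x\le R\},\qquad \mathcal W_\beta(\nu,\nu')=\sup_{\|f\|_{C^{0,\beta}}\le1}|\nu(f)-\nu'(f)|.$$
Here $\|f\|_{C^{0,\beta}}$ is the supremum norm plus the $\beta$-Hölder constant. We set $d(x,\emptyset)=\infty$.

### Previous results

Kim and Kogler [KK, Theorem 1.1] considered a symmetric set $S$ that generates a dense subgroup and has *algebraic entries*. They proved that $S^nx$ is $r$-dense in $\{\mathrm{ht}\le 1/r\}$ for some $n\ll\log(1/r)+\log\mathrm{ht}(x)$, where $\mathrm{ht}$ is a height function on $X$. Their equidistribution theorem concerns $\mu^n$ convolved with an auxiliary Diophantine walk.

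The strongest results I know are due to Bénard and He: [BH1] for $\mathrm{SO}(2,1)$ and $\mathrm{SO}(3,1)$, and [BH2] for all $G$. For admissible $\mu$ they prove:

* $\mu^n*\delta_x\to m_X$ when $\Gamma_\mu x$ is infinite, with no rate;
* an exponential rate when the initial measure already has positive dimension;
* the conclusion of Theorem 1 below when **$\Lambda$ is arithmetic, $\mu$ is finitely supported, and $\Gamma_\mu$ and $\Lambda$ have algebraic entries in a common basis** [BH2, Theorem 1.3].

They describe the removal of such assumptions as a well-known open question; see also [BZ, §1]. In [BH1, §1.1] they suggest that it could be as hard as the spectral gap problem for compact groups.

### New results

Let (H) be the hypothesis that at least one of the following holds.

* **(H1)** $\mathfrak g\not\cong\mathfrak{sl}_2(\mathbb R)$.
* **(H2)** $\operatorname{tr}\mathrm{Ad}\,\lambda$ is algebraic for every $\lambda\in\Lambda$.
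* **(H3)** $\Gamma_\mu$ is dense in $G$ and, in some basis, $\mathrm{Ad}\,g$ has algebraic entries for $\mu$-almost every $g$.

**Theorem 1.** *Let $\mu$ be admissible, assume (H), and let $\beta\in(0,1]$. There is $A>0$ such that for all $x\in X$ and $R\ge2$,*
$$\mathcal W_\beta(\mu^n*\delta_x,m_X)\le \frac1R\quad\text{whenever}\quad n\ge A\Big(\log R+|x|+\log^+\frac1{d(x,W_{R^A})}\Big).$$

The next theorem does not need (H). For $\Gamma=\Lambda$ it is Margulis' commensurator criterion for arithmeticity.

**Theorem 2.** *If $\Lambda$ is not arithmetic, every Zariski-dense subgroup $\Gamma<G$ has only finitely many finite orbits on $X$.*

**Corollary 3.** *(a) In the setting of Theorem 1, suppose that $\Gamma_\mu$ has no finite orbit (for instance, that it is dense), or that $\Lambda$ is not arithmetic. Then the union $W$ of the finite orbits is finite, and for all $x\notin W$ and all $n$,*
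$$\mathcal W_\beta(\mu^n*\delta_x,m_X)\le 4e^{|x|}\max\big(1,d(x,W)^{-1}\big)\,e^{-n/A}.$$

*(b) Let $S\subset G$, not necessarily symmetric, generate a Zariski-dense group with no finite orbit. Assume (H1), or (H2), or that this group is dense and has algebraic entries. There is $C$ such that for all $x,y\in X$ and $0<r\le\frac12$, the set $S^nx$ meets $B_r(y)$ whenever $n\ge C(\log(1/r)+|x|+|y|)$.*

Since $|x|\ll1+\log\mathrm{ht}(x)$, part (b) contains [KK, Theorem 1.1] for non-compact $G$, and removes its algebraicity assumption under (H1) or (H2). For example, any finitely supported measure generating a dense subgroup of $\mathrm{SL}_m(\mathbb R)$, $m\ge2$, equidistributes exponentially fast from every point of $\mathrm{SL}_m(\mathbb R)/\mathrm{SL}_m(\mathbb Z)$.

**What is not proved.** Compact $G$ is not treated. Fuchsian lattices with a transcendental trace are covered by Theorem 1 only under (H3). The constant $A$ comes from an argument by contradiction and is not explicit.

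### Method

Theorem 1 follows from a new closing lemma (Proposition 4), combined with [BH2, Theorem 1.2] along the scheme of [BH1].

If the walk concentrates, an entropy argument produces a small, almost invariant finite set (§3). Most *pairs* of its points are almost fixed by many common words. This forces their relative position to be close to a rational element, and hence forces the steps of the walk to be close to rational elements (§4). Thus algebraicity is deduced rather than assumed.

For arithmetic $\Lambda$ we conclude by comparing heights (§5). The selection of a good place is inspired by Breuillard [Br].

For non-arithmetic $\Lambda$ we conclude by superrigidity (§6). The idea of lifting equidistributing measures to a projective bundle comes from Margulis and Bader–Fisher–Miller–Stover [BFMS]. The use of conjugation-invariant measures is borrowed from Bader–Furman–Sauer [BFS].

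## 2. Quoted results

Each $g\in G$ is $\|g\|$-bi-Lipschitz on $X$. We have $1+d(g,e)\asymp1+\log\|g\|$, and the injectivity radius satisfies $\mathrm{inj}(x)\gg e^{-O(|x|)}$.

Let $\mu$ be admissible. By Markov's inequality there is $L$ such that, for independent $g_i$ of law $\mu$,
$$\mathbb P\big(\|g_1\|\cdots\|g_n\|>e^{Ln}\big)\le e^{-n}.\tag{1}$$

**(I1)** [BH2, Theorem 1.2]. Given $\beta,\kappa\in(0,1]$, there is $\varepsilon>0$ such that the following holds for large $\ell$. If a probability measure $\nu$ satisfies $\nu(B_\rho(y))\le\rho^\kappa$ for all $y\in X$ and $\rho\in[e^{-\ell},e^{-\varepsilon\ell}]$, then for $n\ge\ell$,
$$\mathcal W_\beta(\mu^n*\nu,m_X)\le e^{-\varepsilon\ell}+2\nu\{\mathrm{inj}\le e^{-\varepsilon\ell}\}.$$

**(I2)** [EM, §4]. In a finite-dimensional representation of $\mathrm{Ad}\,G$ with no non-zero invariant vector, for every small $\delta>0$ there is $c>0$ with
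$$\int\|gv\|^{-\delta}d\mu^n(g)\ll e^{-cn}\|v\|^{-\delta}.$$

**(I3)** [EM], [BQ2]; see also [KK, Proposition 3.1]. There are $\mathrm{ht}:X\to[1,\infty)$ and $c>0$, depending on $\mu$, with
$$\mathrm{ht}(x)\gg e^{c|x|},\qquad \mathrm{ht}(gx)\ll\|g\|^{O(1)}\mathrm{ht}(x),\qquad\int\mathrm{ht}(gx)\,d\mu^n(g)\ll e^{-cn}\mathrm{ht}(x)+1.$$

**(I4)** [BQ1]. If $\Gamma$ is Zariski dense, then $m_X$ is the only atomless $\Gamma$-invariant probability measure on $X$. The uniform measures on any sequence of distinct finite $\Gamma$-orbits converge to $m_X$.

Theorem 2 and Proposition 4 pass from $\mathrm{Ad}\,G/\mathrm{Ad}\,\Lambda$ to its finite cover $X$. So **from here to the end of §6 we assume that $G$ has trivial centre**.

Let $\mathbb K=\mathbb C$ if $\mathfrak g$ has a complex structure and $\mathbb K=\mathbb R$ otherwise. Let $N=\dim_{\mathbb K}\mathfrak g$. Then $G=\mathbf G(\mathbb K)^\circ$, where $\mathbf G\subset\mathrm{SL}_N$ is an absolutely simple adjoint group in its adjoint representation. The group $\mathbf G$ spans the matrix algebra $M_N$ and embeds as a closed subgroup of $\mathrm{PGL}_N$. Let $k\subset\mathbb K$ be the field generated by the traces of $\Lambda$.

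**(I5)** [V], [GR], [M, Chapter IX]; see also [BFMS, §3.2].

* In a suitable basis, $\Lambda\subset \mathrm{GL}_N(k)$ and $\mathbf G$ is defined over $k$. Put $G_k=G\cap\mathbf G(k)$.
* Under (H1) or (H2), $k$ is a number field. Let $v_0$ be the place given by $k\subset\mathbb K$.
* $\Lambda$ is arithmetic if and only if $k$ is a number field and $\Lambda$ is bounded in $\mathbf G(k_v)$ for every $v\ne v_0$.
* If $\Lambda$ is arithmetic, then $\mathbf G(k_v)$ is compact for archimedean $v\neq v_0$, and $\Lambda$ has finite index in the stabiliser in $G_k$ of an $\mathcal O_k$-lattice $\mathcal L\subset k^N$.
* If $\Lambda$ is not arithmetic, then $G$ has real rank one.

**(I6)** [Z, §3.2], [BDL]. Let a linear algebraic group act on a variety, over a local field of characteristic zero. Its orbits on probability measures are locally closed. The stabiliser of a probability measure is compact modulo the subgroup fixing the support pointwise.

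**(I7)** Let $G$ have rank one, with split Cartan subgroup $(a_t)$. Every Zariski-dense subgroup contains a Zariski-dense Schottky group $\Gamma_1$ [Be]. The space $G/\Gamma_1$ carries an $(a_t)$-invariant mixing probability measure ([W, Theorem 1.1], and [Ba] for $\mathrm{PSL}_2(\mathbb R)$).

## 3. The closing lemma

**Proposition 4.** *Let $\mu$ be admissible and assume (H). There is $C_0$ such that for all $n\ge C_0$, all $0<\rho\le e^{-C_0n}$, and all $x,y\in X$ with $|x|\le n$,*
$$\mu^n\{g:d(gx,y)\le\rho\}\ge e^{-n/C_0}\quad\Longrightarrow\quad d(x,W_{e^{C_0n}})\le e^{C_0n}\rho.$$

For probability measures $\nu,\nu'$ on $X$, let $\Delta_r(\nu,\nu')$ be the infimum of $\mathbb P(d(z,z')>r)$ over all couplings $(z,z')$. Then $\Delta_0$ is the total variation distance $\|\nu-\nu'\|$, and
$$\Delta_{r+r'}(\nu,\nu'')\le\Delta_r(\nu,\nu')+\Delta_{r'}(\nu',\nu''),\qquad\Delta_{\|g\|r}(g\nu,g\nu')\le\Delta_r(\nu,\nu').\tag{2}$$

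**Definition.** Let $\Gamma<G$ be Zariski dense. An *almost periodic sequence* for $\Gamma$ consists of integers $n_j$, reals $r_j>0$, and probability measures $\nu_j$ with finite supports $F_j\subset X$, such that:

1. $n_j\to\infty$ and $\log(1/r_j)/n_j\to\infty$;
2. $\#F_j\le e^{o(n_j)}$, and $|z|=O(n_j)$ for $z\in F_j$;
3. for each $\gamma\in\Gamma$ there is $M$ with $\Delta_{Mr_j}(\gamma\nu_j,\nu_j)\to0$.

**Proposition 5.** *Assume that $k$ is a number field, or that $\Gamma$ is dense with algebraic entries in some basis. For any almost periodic sequence there are, along a subsequence, finite $\Gamma$-orbits $O_j$ with*
$$\#O_j\le e^{O(n_j)},\qquad d(F_j,O_j)\le e^{O(n_j)}r_j.$$

Here $d(F,O)$ is the least distance between a point of $F$ and a point of $O$. Proposition 5 is proved in §§4–6.

*Proof of Proposition 4, given Proposition 5.* Suppose the statement fails with $C_0=j$ for every $j\ge2$, with data $n,\rho,x,y$ depending on $j$. Put $r=e^{Ln}\rho$ and $p=\frac12e^{-n/j}$. Let $g_1,\dots,g_n\in\operatorname{supp}\mu$ be independent with law $\mu$, and set
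$$x_t=g_t\cdots g_1x,\qquad y_t=(g_n\cdots g_{t+1})^{-1}y\qquad(0\le t\le n).$$
Let $E$ be the event that $d(x_n,y)\le\rho$ and $\prod\|g_i\|\le e^{Ln}$. By (1), $\mathbb P(E)\ge p$. On $E$ we have $d(x_t,y_t)\le r$ for all $t$.

*Few places are visited.* Let
$$Z_t=\{z:\mathbb P(d(y_t,z)\le r)\ge p/(2n+2)\}.$$
Since $x_t$ and $y_t$ are independent, $\mathbb P(E\cap\{x_t\notin Z_t\})\le p/(2n+2)$. So $E'=E\cap\{x_t\in Z_t\text{ for all }t\}$ has probability at least $p/2$.

Among the values taken by $x_0,\dots,x_n$ on $E'$, choose a maximal set $F$ with pairwise distances greater than $2r$. The closed $r$-balls around its points are disjoint, so $\#(F\cap Z_t)\le(2n+2)/p$. Hence $\#F\le e^{o(n)}$. Every point of $F$ has the form
$$gx,\qquad g\in\Gamma_\mu,\quad\|g\|\le e^{Ln}.\tag{3}$$

*Almost invariance.* From now on, all laws are conditioned on $E'$. The relative entropy of the law of $(g_1,\dots,g_n)$ with respect to $\mu^{\otimes n}$ is at most $\log(2/p)=o(n)$. The point $x_{t-1}$ is a function of $g_1,\dots,g_{t-1}$. So the chain rule and the data processing inequality give
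$$\sum_{t=1}^n\mathrm{KL}\big(\mathrm{law}(x_{t-1},g_t)\,\big\|\,\mathrm{law}(x_{t-1})\otimes\mu\big)=o(n).$$
The chain rule in the reverse order gives the same bound with $y_t$ in place of $x_{t-1}$.

Take $t$ uniform in $\{1,\dots,n\}$ and independent of the rest. Let $\nu^-$ and $\nu^+$ be the laws of $x_{t-1}$ and $y_t$. By convexity and Pinsker's inequality,
$$\|\mathrm{law}(x_{t-1},g_t)-\nu^-\otimes\mu\|\to0,\qquad\|\mathrm{law}(y_t,g_t)-\nu^+\otimes\mu\|\to0.$$
So the law of $g_t$ is $o(1)$-close to $\mu$. Moreover, on average over $g$, the conditional laws of $x_{t-1}$ and $y_t$ given $g_t=g$ are $o(1)$-close to $\nu^-$ and $\nu^+$. Since $d(g_tx_{t-1},y_t)\le r$, it follows that
$$\int\Delta_r(g\nu^-,\nu^+)\,d\mu(g)\to0.$$
Also $\Delta_r(\nu^+,\nu^-)\le1/n$, because the laws of $x_t$ and $x_{t-1}$ differ by at most $1/n$.

Let $\nu$ be the image of $\nu^-$ under a nearest-point map to $F$. By (2), $\int\Delta_{6\|g\|r}(g\nu,\nu)\,d\mu(g)\to0$. Along a subsequence the integrand tends to $0$ for $\mu$-almost every $g$.

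Choose a countable dense subset of $\operatorname{supp}\mu$ consisting of such $g$, with algebraic entries in case (H3). Let $\Gamma$ be the group it generates. Then $\Gamma$ is dense in $\Gamma_\mu$, so it is Zariski dense and has the same finite orbits. By (2) and (3), the data $(n,r,\nu)$ form an almost periodic sequence for $\Gamma$.

Proposition 5 and (3) now give a finite $\Gamma_\mu$-orbit of size $e^{O(n)}$ within $e^{O(n)}\rho$ of $x$. The implied constants do not depend on $j$, so this is a contradiction for large $j$. ∎

## 4. Almost periodic sequences are nearly rational

Fix an almost periodic sequence. We often drop the index $j$, and all statements are for large $j$. Implied constants may depend on the sequence and on finitely many fixed elements of $\Gamma$. They do not depend on $j$, on points of $F$, or on the random words below.

Write $a\approx b$ if the distance between $a$ and $b$ is at most $e^{O(n)}r$. For elements of $G$ of norm $e^{O(n)}$, this means the same for the Riemannian and the matrix distance. It is preserved under boundedly many products and inverses.

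For a finite symmetric set $S\subset\Gamma$ containing $e$, let $\mu_S$ be the uniform measure on $S$. Fix one such set $S_0$ that generates a Zariski-dense subgroup.

**Lemma 6.** *The sequence $(\nu_j)$ is tight. If $O$ is a finite $\Gamma$-invariant set with $d(F_j,O)/r_j\to\infty$, then every limit of $(\nu_j)$ gives zero mass to $O$.*

*Proof.* Let $\nu_\infty$ be a limit on the one-point compactification of $X$. For the first assertion put $O=\{\infty\}$ and $V=\mathrm{ht}$, the function of (I3) for $\mu_{S_0}$. For the second put $V=d(\cdot,O)^{-\delta}$ with $\delta$ small. We must show $\nu_\infty(O)=0$.

In both cases there is a constant $K$ with the following property. For each fixed $g\in\Gamma$ and large $j$, if $z,z'\in F$ and $d(gz,z')=O(r)$, then $V(gz)\ge V(z')/K$ and $V(g^{-1}z')\ge V(z)/K$. Therefore
$$\frac{V(gz)}{V(z)}+\frac{V(g^{-1}z')}{V(z')}\ge\frac2K.\tag{4}$$
By (I3), or by (I2) applied to $\mathfrak g$, there is $m$ such that
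$$\int V(gz)\,d\mu_{S_0}^m(g)\le \frac{V(z)}{2K}\qquad(z\in U\setminus O)$$
for every sufficiently small closed neighbourhood $U$ of $O$.

Given $U$, choose an open neighbourhood $U'\subset U$ of $O$ so small that $z\in U'$, $g\in S_0^m$ and $d(gz,z')=O(r)$ imply $z'\in U$. Integrate (4) over $\{z\in U',\ d(gz,z')=O(r)\}$ against the couplings from condition 3. Then integrate against the symmetric measure $\mu_{S_0}^m$. This gives
$$\tfrac2K\big(\nu_j(U')-o(1)\big)\le\tfrac1K\nu_j(U).$$
So $2\nu_\infty(O)\le\nu_\infty(U)$. Shrinking $U$ gives $\nu_\infty(O)=0$. ∎

**Lemma 7.** *Let $S\subset\Gamma$ be finite and symmetric, with $e\in S$. For all $(z,z')\in F^2$ outside a set of $\nu\otimes\nu$-measure $o(1)$,*
$$\mu_S^{2n}\{w:wz\approx z,\ wz'\approx z'\}\ge e^{-o(n)}.\tag{5}$$

*Proof.* Let $\pi=\nu\otimes\nu$, and let $G$ act diagonally on $X^2$. For each $s\in S$, condition 3 gives a measure $c_s$ on $F^2\times F^2$ such that:

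* both marginals are at most $\pi$;
* the total mass is at least $1-\epsilon$, where $0<\epsilon=o(1)$;
* $d(sp,p')=O(r)$ for all $(p,p')$ in the support.

Averaging $c_s(p,p')$ with $c_{s^{-1}}(p',p)$, we may assume that these two numbers are equal.

Define a Markov chain on $F^2$. At $p$, draw $s\in S$ uniformly. With probability $c_s(p,p')/\pi(p)$, move to $p'$ and record the letter $s$. With the remaining probability, stay at $p$, record $e$, and call the step a failure.

The chain is reversible with respect to $\pi$. So, started from $\pi$, it has at most $\epsilon n$ failures in $n$ steps on average. Hence, for every $p$ outside a set of measure $\sqrt\epsilon$, the chain started at $p$ has at most $2\sqrt\epsilon\,n$ failures with probability at least $\frac12$.

Fix such a $p$. At least half of all words of length $n$ in the alphabet $S$ lie within Hamming distance $2\sqrt\epsilon\,n$ of a word that can be recorded from $p$. These Hamming balls have $e^{o(n)}$ elements. So a proportion $e^{-o(n)}$ of all words can be recorded.

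If $s_1,\dots,s_n$ can be recorded, then $s_n\cdots s_1p\approx p'$ for some $p'\in F^2$. As $\#F^2\le e^{o(n)}$, a proportion $e^{-o(n)}$ of all words share the same $p'$. If $w_1,w_2$ are the products of two such words, then $w_1^{-1}w_2p\approx p$. ∎

### Proof of Proposition 5 for dense algebraic $\Gamma$

We show that no almost periodic sequence exists in this case. By [BG], $\Gamma$ contains a dense free subgroup. So for every $\eta>0$ it contains two elements $a,b$ within $\eta$ of $e$ that generate a free group of rank two. Let $S=\{e,a^{\pm1},b^{\pm1}\}$. By Kesten's theorem, every atom of $\mu_S^{2n}$ has mass at most $\vartheta^n$, with $\vartheta<1$ an absolute constant.

By Lemmas 6 and 7 there is $z=g\Lambda$, with $g$ bounded, such that $\mu_S^{2n}\{w:wz\approx z\}\ge e^{-o(n)}$. Each such $w$ satisfies $g^{-1}wg\approx\lambda$ for some $\lambda\in\Lambda$ with $d(\lambda,e)\le2\eta n+O(1)$. There are $O(e^{C\eta n})$ such $\lambda$, with $C$ independent of $\eta$.

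By Liouville's inequality, distinct elements of $S^{2n}$ are $e^{-O(n)}$-separated, so they give distinct $\lambda$. Thus $e^{-o(n)}\ll e^{C\eta n}\vartheta^n$, which is false for small $\eta$. ∎

### Rational approximation

For the rest of §4 and in §5, $k$ is a number field. Let $h$ denote the absolute logarithmic Weil height of a tuple of algebraic numbers.

Boundedly many field operations on numbers of height at most $T$ give numbers of height $O(T+1)$. A non-zero $\alpha\in k$ satisfies $\big|\log|\alpha|\big|\le[k:\mathbb Q]h(\alpha)$. Since $\log(1/r)/n\to\infty$, this gives:

**(L)** *If $\alpha\approx\alpha'$ and both have entries in $k$ of height $O(n)$, then $\alpha=\alpha'$.*

**Lemma 8.** *For $\lambda\in\Lambda$ we have $h(\lambda)\ll1+\log\|\lambda\|$.*

*Proof.* For arithmetic $\Lambda$ this follows from (I5). For cocompact $\Lambda$ it follows from $h(gg')\le h(g)+h(g')+\log N$, since the word length of $\lambda$ is $O(1+\log\|\lambda\|)$.

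In the remaining case $G$ has rank one. By [GR], we can remove from the symmetric space a $\Lambda$-invariant family of horoballs, at mutual distance at least $1$, so that $\Lambda$ acts cocompactly on the complement. The horoballs form finitely many orbits. Each bounding horosphere carries a cocompact action of a unipotent subgroup of $\Lambda$.

Fix a point $o$ in the complement. Cut the geodesic $[o,\lambda o]$ into $O(1+d(o,\lambda o))$ pieces with endpoints in the complement, each of length at most $1$ or crossing a single horoball. Approximating the endpoints by points of $\Lambda o$, we obtain
$$\lambda=\lambda_1\cdots\lambda_m,\qquad\sum_i(1+\log\|\lambda_i\|)\ll1+\log\|\lambda\|,$$
where each $\lambda_i$ lies in a fixed finite set or in one of finitely many unipotent cusp groups.

The logarithms of the elements of a cusp group span a discrete $\mathbb Z$-module of matrices over $k$ (Malcev). In a basis of this module, $\log\lambda_i$ has integer coordinates of size $O(\|\lambda_i\|^{O(1)})$. So $h(\lambda_i)\ll1+\log\|\lambda_i\|$, and the lemma follows by summing. ∎

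**Proposition 9.** *Along a subsequence there are elements $u_j\to u_\infty$ of $G$ with $u_j\Lambda\in F_j$, and probability measures $\tilde\nu_j$ on $G_k/\Lambda$ with $u_j\tilde\nu_j-\nu_j\to0$ weakly, with the following property. For each $\gamma\in\Gamma$ and large $j$ there is $\gamma_j\in G_k$ with*
$$h(\gamma_j)=O(n_j),\qquad\gamma_j\approx u_j^{-1}\gamma u_j,\qquad\|\gamma_j\tilde\nu_j-\tilde\nu_j\|\to0.$$
*For fixed $\gamma,\gamma'$ we have $(\gamma\gamma')_j=\gamma_j\gamma'_j$ for large $j$.*

*Proof.* Write each $z\in F$ as $g_z\Lambda$ with $d(g_z,e)=|z|$.

*Step 1: if $(z,z')$ satisfies (5) for $S_0$, then $t=g_z^{-1}g_{z'}$ satisfies $t\approx q$ for some $q\in G_k$ of height $O(n)$.*

Let $\Omega\subset S_0^{2n}$ be the set in (5). For $w\in\Omega$ there are $\lambda_w,\lambda'_w\in\Lambda$ with
$$wg_z\approx g_z\lambda_w,\qquad wg_{z'}\approx g_{z'}\lambda'_w.$$
They have height $O(n)$ by Lemma 8, and $\lambda_wt\approx t\lambda'_w$. Consider
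$$\mathcal E=\{M\in M_N(\mathbb K):\lambda_wM=M\lambda'_w\text{ for all }w\in\Omega\}.$$
A maximal non-vanishing minor of this linear system has modulus at least $e^{-O(n)}$. By Cramer's rule, $t\approx t^*$ for some $t^*\in\mathcal E$. In particular $t^*$ is invertible.

We claim that $\dim\mathcal E=1$. Otherwise there is $M\in\mathcal E$ such that $P=g_zMg_{z'}^{-1}$ has trace $0$ and norm $1$. Then $wPw^{-1}\approx P$ for all $w\in\Omega$. By Schur's lemma, conjugation on traceless matrices has no non-zero invariant vector. So (I2) gives $\mu_{S_0}^{2n}(\Omega)\ll e^{-cn}$, contradicting (5).

Thus the line $\mathcal E=[t^*]$ is a $k$-point of $\mathbb P(M_N)$ of height $O(n)$, and $[t^*]\approx[t]$. The Zariski closure of $\mathbf G$ in $\mathbb P(M_N)$ is cut out by finitely many forms over $k$. They vanish at $[t]$, hence at $[t^*]$ by (L). As $t^*$ is invertible, $[t^*]=[q]$ for some $q\in\mathbf G(k)$.

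Since $\det q=1$, we have $h(q)=O(n)$. Since $[t^{-1}q]\approx[e]$ and $\mathbf G(\mathbb K)$ is a closed Lie subgroup of $\mathrm{PGL}_N(\mathbb K)$, we get $q\approx t$ and $q\in G$.

*Step 2.* By Lemma 7, Fubini and tightness, there is $z_0\in F$ in a fixed compact set such that $(z_0,z)$ satisfies (5) for all $z$ in a set $F'$ of measure $1-o(1)$. Put $u_j=g_{z_0}$, and pass to a subsequence along which $u_j$ converges.

For $z\in F'$, Step 1 gives $q_z\in G_k$ of height $O(n)$ with $g_z\approx u_jq_z$. Put $q_z=e$ for the other $z$. Let $\tilde\nu_j$ be the image of $\nu_j$ under $z\mapsto q_z\Lambda$.

Fix $\gamma\in\Gamma$. There is a coupling $(z,z')$ of $\nu$ with itself such that, with probability $1-o(1)$, both points lie in $F'$ and $\gamma z\approx z'$. For such a pair, $\gamma g_z\approx g_{z'}\lambda$ with $\lambda\in\Lambda$ of height $O(n)$. Hence
$$u_j^{-1}\gamma u_j\approx q_{z'}\lambda q_z^{-1}.$$
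By (L), the right side does not depend on the pair. Call it $\gamma_j$. Then $\gamma_jq_z\Lambda=q_{z'}\Lambda$ with probability $1-o(1)$, so $\|\gamma_j\tilde\nu_j-\tilde\nu_j\|\to0$. Multiplicativity follows from (L). ∎

## 5. Proposition 5 for arithmetic lattices

Assume that $\Lambda$ is arithmetic, and keep the notation of Proposition 9. Let $D=N^2$. By Zariski density we can choose $B=\{b^1,\dots,b^{2D-1}\}\subset\Gamma$ (superscripts are indices) such that any $D$ of its elements form a basis of $M_N(\mathbb K)$. For large $j$ the elements $b^i_j$ have the same property.

**Lemma 10.** *For each $\gamma\in\Gamma$ we have $\operatorname{tr}\gamma_j=\operatorname{tr}\gamma\in\mathcal O_k$ for large $j$.*

*Proof.* We have $\operatorname{tr}\gamma_j\to\operatorname{tr}\gamma$. By (I5), $\operatorname{tr}\gamma_j$ is bounded at all archimedean places. Only finitely many elements of $\mathcal O_k$ satisfy such bounds. So it suffices to prove that $\operatorname{tr}\gamma_j\in\mathcal O_k$ for large $j$.

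Let $h_f(\alpha)=\sum_{v\nmid\infty}w_v\log^+|\alpha|_v$ be the contribution of the finite places to $h(\alpha)$, with the usual weights $w_v$. Put
$$\Sigma=B\cup\{e,\gamma\},\qquad T=\max_{a\in\Sigma^3}h_f(\operatorname{tr}a_j).$$
Suppose that $T>0$ for infinitely many $j$, and consider only these $j$. Then $T\ge(\log2)/[k:\mathbb Q]$. So all the traces $\operatorname{tr}a_j$, $a\in\Sigma^3$, have height $O(T)$.

*Objects of height $O(T)$.* Use the coordinates on $M_N$ given by the basis $b^1_j,\dots,b^D_j$. For $s\in\Sigma$, left multiplication by $s_j$ has matrix
$$\big(\operatorname{tr}b^i_jb^l_j\big)_{i,l}^{-1}\,\big(\operatorname{tr}b^i_js_jb^l_j\big)_{i,l},$$
which has height $O(T)$. The same bound follows for $s\in\Sigma^3$.

Choose $a\in\Sigma^3$ attaining the maximum $T$. By the ultrametric inequality, $a_j$ has an eigenvalue $\alpha$ with $h_f(\alpha)\ge T/N$. Also $h(\alpha)=O(T)$. Like every element of $\mathbf G$ in the adjoint representation, $a_j$ also has the eigenvalue $1$.

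Let $K=k(\alpha)$. Divide the minimal polynomial of $a_j$ by the linear factor with root $\alpha$, respectively $1$, and evaluate at $a_j$. This gives non-zero $P_1,P_2\in M_N(K)$ with
$$P_1a_j=\alpha P_1,\qquad P_2a_j=P_2.\tag{6}$$

For $i=1,2$ and any $B'\subset B$ with $D$ elements, the linear map $\xi\mapsto(P_ib_j\xi)_{b\in B'}$ is injective on $M_N$, because $P_iM_N\xi=0$ forces $\xi=0$. By Cramer's rule it has a left inverse of height $O(T)$ in our coordinates.

*Choice of a place.* Consider all matrix entries of these left inverses, and of the left multiplications by $P_1$, $P_2$ and the $b_j$. For a finite place $v$ of $K$, let $Q_v$ be the maximum of $1$ and their $v$-adic absolute values. Then $\sum_vw_v\log Q_v\le C_1T$, with $C_1$ independent of $j$. As $h_f(\alpha)\ge T/N$, some finite place $v$ satisfies
$$|\alpha|_v>1,\qquad Q_v\le|\alpha|_v^{C_1N}.\tag{7}$$

Give $M_N(K_v)$ the supremum norm in our coordinates, and let
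$$U=\Big\{[\xi]\in\mathbb P(M_N(K_v)):P_2\xi\neq0,\ \ Q_v^{-3}\le\frac{\|P_1\xi\|}{\|P_2\xi\|}\le Q_v^3\Big\}.$$
This set has two properties.

(i) *The sets $b_j^{-1}U$, $b\in B$, cover the projective space.* Indeed, let $\|\xi\|=1$. For each $i$, at most $D-1$ elements $b\in B$ satisfy $\|P_ib_j\xi\|<Q_v^{-1}$. So for some $b$ both norms lie in $[Q_v^{-1},Q_v^2]$.

(ii) *For a fixed integer $m>6C_1N$, the sets $a_j^{ml}U$, $l\ge0$, are disjoint.* Indeed, by (6) and (7), $a_j^m$ multiplies the ratio by $|\alpha|_v^m>Q_v^6$.

*Contradiction.* The group $\Lambda$ is bounded at $v$. So, acting by left multiplication, it preserves a probability measure $\omega$ on $\mathbb P(M_N(K_v))$. Put
$$\theta=\int q\omega\,d\tilde\nu_j(q\Lambda).$$
For $s\in\Sigma^3$ we have $\|s_j\theta-\theta\|\le\|s_j\tilde\nu_j-\tilde\nu_j\|=o(1)$. By (i), $\theta(U)\ge\frac1{2D}-o(1)$. By (ii) with $0\le l<4D$, $\theta(U)\le\frac1{4D}+o(1)$. These bounds are incompatible. ∎

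*Proof of Proposition 5 for arithmetic $\Lambda$.* Let $\iota_j$ be the linear automorphism of $M_N(\mathbb K)$ sending $b^i$ to $b^i_j$ for $i\le D$. Coordinates in these bases are determined by traces. So Lemma 10 gives $\iota_j(\gamma)=\gamma_j$ for each fixed $\gamma\in\Gamma$ and large $j$.

Taking $\gamma=b^ib^l$ shows that $\iota_j$ is an algebra automorphism. Hence $\iota_j(M)=c_j^{-1}Mc_j$ with $c_j\in\mathrm{PGL}_N(\mathbb K)$, and $c_j\approx u_j$. Taking $\gamma\in S_0$ shows that $c_j$ normalises $\mathbf G$. The identity component of this normaliser is $G$, so $c_j\in G$ for large $j$.

All traces of $\Gamma$ lie in $\mathcal O_k$. So the coordinates of the elements of $\Gamma$ in the basis $(b^i)_{i\le D}$ lie in $k$ and have a common denominator. Since $h(b_j^i)=O(n)$, it follows that $\iota_j(\Gamma)\subset G_k$, and that for some positive integer $m_j\le e^{O(n)}$,
$$m_j\mathcal L\subset\iota_j(\gamma)\mathcal L\subset m_j^{-1}\mathcal L\qquad\text{for all }\gamma\in\Gamma.$$
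There are $m_j^{O(1)}$ subgroups between $m_j\mathcal L$ and $m_j^{-1}\mathcal L$, and $\Lambda$ has finite index in the stabiliser of $\mathcal L$. So the orbit $\Gamma c_j\Lambda=c_j\iota_j(\Gamma)\Lambda$ has $e^{O(n)}$ points. It contains $c_j\Lambda\approx u_j\Lambda\in F_j$. ∎

## 6. Non-arithmetic lattices

In the next proposition, $k$ need not be a number field.

**Proposition 11.** *Let $\Gamma$ be Zariski dense, and let $\tilde\nu_j$ be probability measures on $G_k/\Lambda\subset X$ converging to $m_X$. Suppose that every $\gamma\in\Gamma$ is a limit of elements $\gamma_j\in G_k$ with $\|\gamma_j\tilde\nu_j-\tilde\nu_j\|\to0$. Then $\Lambda$ is arithmetic.*

*Proof.* Suppose not. Then $G$ has rank one. There is an embedding $\sigma$ of $k$ in a local field $\mathbb L$, different from the identity and from complex conjugation, such that $\sigma(\Lambda)$ is unbounded. If $k$ is a number field, this is (I5). Otherwise, take $\sigma:k\to\mathbb C$ sending a transcendental trace to a transcendental number of very large modulus.

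Let $\mathbf H=\mathbf G^\sigma$ and $H=\mathbf H(\mathbb L)$. The group $\sigma(\Lambda)$ is Zariski dense in $\mathbf H$. We need two facts.

**(a)** *$\sigma|_\Lambda$ does not extend to a continuous homomorphism $\Phi:G\to H$.*

If it did, $\mathbb L$ would be archimedean, since $G$ is connected. The derivative of $\Phi$ would map a simple factor of $\mathfrak g\otimes_{\mathbb R}\mathbb C$ isomorphically onto the complex Lie algebra of $\mathbf H$. Then $\operatorname{tr}\circ\,\Phi$ would equal $\operatorname{tr}$ or its complex conjugate. Traces generate $k$, so this contradicts the choice of $\sigma$.

**(b)** *A $\sigma(\Lambda)$-invariant finite measure on an $\mathbf H$-variety is supported on $\mathbf H$-fixed points.*

The pointwise fixator of the support is algebraic and normalised by $\sigma(\Lambda)$. So it is $\mathbf H$ or trivial. If it were trivial, (I6) would make $\sigma(\Lambda)$ bounded.

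*Step 1: a $\Gamma$-invariant measure on a bundle over $X^2$.* Let $\bar H$ be the closure of $H$ in the compact space $\mathbb P(M_N(\mathbb L))$. The set $\bar H\setminus H$ consists of classes of singular matrices. Let $\mathcal P$ be the quotient of $G\times G\times\bar H$ by
$$(g,g',\xi)\sim(g\lambda,\ g'\lambda',\ \sigma(\lambda)^{-1}\xi\,\sigma(\lambda'))\qquad(\lambda,\lambda'\in\Lambda).$$
This is a bundle over $X^2$ with compact fibre. The group $G$ acts on it by left multiplication on the first two coordinates.

Over $(G_k/\Lambda)^2$ there is a well-defined $G_k$-equivariant section
$$(q\Lambda,q'\Lambda)\mapsto[q,q',\sigma(q^{-1}q')].$$
Push $\tilde\nu_j\otimes\tilde\nu_j$ forward by this section and take a weak limit $\eta$. Then $\eta$ is a $\Gamma$-invariant probability measure on $\mathcal P$ projecting to $m_X\otimes m_X$.

*Step 2: $\eta$ is $G$-invariant.* Take $\Gamma_1\subset\Gamma$ and the mixing measure $m_Y$ on $Y=G/\Gamma_1$ from (I7). For $y=g\Gamma_1$ put $\eta_y=g\eta$. The measure $\bar\eta=\int\eta_y\,dm_Y(y)$ is $(a_t)$-invariant.

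Trivialise $\mathcal P$ measurably. Then $a=a_1$ acts by $(b,\xi)\mapsto(ab,\tau(b)\xi)$, where $b\in X^2$ and $\tau(b)\in H\times H$. The fibre measures satisfy
$$\bar\eta_{ab}=\tau(b)\bar\eta_b,\qquad\eta_{ay,ab}=\tau(b)\eta_{y,b}.$$
By the Howe–Moore theorem, $a$ is mixing on $X^2$. By (I6) and ergodicity, almost all $\bar\eta_b$ lie in one $H\times H$-orbit. After changing the trivialisation, $\bar\eta_b=\omega$ is constant and $\tau(b)\in\operatorname{Stab}(\omega)$.

By (I6) again, $\operatorname{Stab}(\omega)$ acts on $Z=\operatorname{supp}\omega$ through a compact group. So it preserves a compatible metric $\mathsf d$ on the compact space $\mathrm{Prob}(Z)$. Almost every $\eta_{y,b}$ lies in $\mathrm{Prob}(Z)$.

The function $\mathsf d(\eta_{y,b},\eta_{y',b})$ is $a$-invariant on $Y\times Y\times X^2$, which is ergodic. So it is almost surely constant. Two independent samples from a measure on a compact metric space are arbitrarily close with positive probability. Hence the constant is $0$, and $\eta_y=\bar\eta$ for almost every $y$.

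The stabiliser of $\eta$ in $G$ is therefore a closed subgroup containing a conjugate of $(a_t)$. Its Lie algebra is non-zero and normalised by $\Gamma$, so it equals $\mathfrak g$.

*Step 3: $\sigma$ extends.* By Step 2, the fibre measure of $\eta$ at $(g,g')$ has the form $\psi(g^{-1}g')$. Here $\psi:G\to\mathrm{Prob}(\bar H)$ is measurable and satisfies, almost everywhere,
$$\psi(\lambda g\lambda')=\sigma(\lambda)\psi(g)\sigma(\lambda')\qquad(\lambda,\lambda'\in\Lambda).\tag{8}$$

Push the restriction of $\psi(g)$ to $\bar H\setminus H$ forward by $\xi\mapsto\operatorname{im}\xi$. This gives a measure on the proper non-zero subspaces of $\mathbb L^N$, which by (8) depends only on $g\Lambda$. Its average over $X$ is $\sigma(\Lambda)$-invariant. Since $\mathbf H$ acts irreducibly, (b) shows that the average is zero. So $\psi(g)\in\mathrm{Prob}(H)$ almost surely.

Let $\check\psi(g)$ be the image of $\psi(g)$ under inversion. By (8), the convolution
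$$\psi(g)*\psi(g^{-1}g')*\check\psi(g')$$
depends only on $(g\Lambda,g'\Lambda)$. Its average over $X^2$ is invariant under conjugation by $\sigma(\Lambda)$. As $\mathbf H$ has trivial centre, (b) shows that this average is $\delta_e$.

A convolution of probability measures is a Dirac mass only if each factor is. So $\psi(g)=\delta_{\Phi(g)}$, and $\Phi(g)\Phi(g^{-1}g')=\Phi(g')$ almost everywhere. Such a map agrees almost everywhere with a continuous homomorphism [Z, Appendix B]. By (8), this homomorphism extends $\sigma|_\Lambda$, contradicting (a). ∎

*Proof of Theorem 2.* Suppose that $\Gamma$ has infinitely many distinct finite orbits $O_j$. They equidistribute by (I4), so we can choose $u_j\to e$ with $u_j\Lambda\in O_j$. The kernel $\Gamma^{(j)}$ of the action on $O_j$ has finite index in $\Gamma$, so it is Zariski dense.

Let $g\Lambda\in O_j$. The matrix $M=u_j^{-1}g$ solves the system
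$$(u_j^{-1}\gamma u_j)M=M(g^{-1}\gamma g)\qquad(\gamma\in\Gamma^{(j)}).$$
Both bracketed matrices lie in $\Lambda$, so the system is defined over $k$. By Schur's lemma its solution space is a line. Hence $u_j^{-1}g\in G_k$.

Thus $u_j^{-1}O_j\subset G_k/\Lambda$. Taking $g=\gamma u_j$ shows that $\gamma_j=u_j^{-1}\gamma u_j\in G_k$ for all $\gamma\in\Gamma$. Proposition 11, applied to the uniform measures on $u_j^{-1}O_j$, shows that $\Lambda$ is arithmetic. ∎

*End of the proof of Proposition 5.* It remains to treat a non-arithmetic $\Lambda$ with $k$ a number field. By Theorem 2, the union $W$ of the finite $\Gamma$-orbits is finite. If $d(F_j,W)=O(r_j)$ along a subsequence, we are done.

Otherwise, Lemma 6 shows that every limit of $(\nu_j)$ is a probability measure giving no mass to $W$. Such a limit is $\Gamma$-invariant by condition 3. Atoms of an invariant probability measure lie on finite orbits, so the limit is atomless. By (I4), $\nu_j\to m_X$.

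The measures $\tilde\nu_j$ of Proposition 9 then also converge to $m_X$. They satisfy the hypotheses of Proposition 11 for $u_\infty^{-1}\Gamma u_\infty$. So $\Lambda$ is arithmetic, a contradiction. ∎

This completes the proof of Proposition 4.

## 7. Proofs of Theorem 1 and Corollary 3

We again allow $G$ to have finite centre. The next lemma is a standard Margulis-function estimate, as in [BQ1] and [BH1].

**Lemma 12.** *There are $\delta,c>0$ such that $\mathrm{inj}^{-\delta}\ll\mathrm{ht}$ and, for all $z\ne z'$ and all $n$,*
$$\int d(gz,gz')^{-\delta}d\mu^n(g)\ll e^{-cn}d(z,z')^{-\delta}+\mathrm{ht}(z).$$

*Proof.* Choose $\delta\le1$ so small that $\mathrm{inj}^{-\delta}\ll\mathrm{ht}$, that $\int\|g\|^{3\delta}d\mu<\infty$, and that (I2) holds for $\mathfrak g$. Let $c_0>0$ be a small constant.

Suppose first that $d(z,z')\le c_0\|g\|^{-2}\mathrm{inj}(z)$. Write $z'=\exp(v)z$ with $v$ shortest. Then $\|v\|\ge d(z,z')$ and $d(gz,gz')\ge\frac12\|\mathrm{Ad}(g)v\|$. In the opposite case, $d(gz,gz')\ge c_0\|g\|^{-3}\mathrm{inj}(z)$.

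So (I2) gives, for a fixed large $m$,
$$\int d(gz,gz')^{-\delta}d\mu^m(g)\le\tfrac12d(z,z')^{-\delta}+O(\mathrm{ht}(z)).$$
Iterating and using (I3) proves the lemma when $m$ divides $n$. The Lipschitz bound handles the remaining fewer than $m$ steps. ∎

*Proof of Theorem 1.* Let $\ell\ge C_0$ be a large integer, and put
$$Q=\ell+|x|+\log^+\frac1{d(x,W_{e^{C_0\ell}})}.$$
We may assume that $Q$ is finite. Implied constants below do not depend on $x$ or $\ell$.

*Returning from the cusp.* By (I3) there is $n_0=O(Q)$, with $n_0\ge\ell$, such that
$$\int\mathrm{ht}\,d(\mu^n*\delta_x)=O(1)\qquad\text{for all }n\ge n_0.\tag{9}$$
By (9) and (1), outside a set of $\mu^{n_0}$-measure $O(e^{-c\ell})$ we have $|gx|\le\ell$ and $\|g\|\le e^{Ln_0}$. Since $W_{e^{C_0\ell}}$ is $\Gamma_\mu$-invariant, these $g$ satisfy $d(gx,W_{e^{C_0\ell}})\ge e^{-Ln_0-Q}$.

*Non-concentration at one scale.* Let $\rho_0=\frac12e^{-C_0\ell-Ln_0-Q}$. Apply Proposition 4 with $n=\ell$ at these points $gx$. It shows that $\nu_1=\mu^{\ell+n_0}*\delta_x$ gives mass $O(e^{-c_1\ell})$ to every closed ball of radius $\rho_0$, for a constant $c_1>0$.

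*Positive dimension.* With $c,\delta$ as in Lemma 12, choose $n_1=O(Q)$ such that $e^{-cn_1}\rho_0^{-\delta}\le1$. Let $\nu_2=\mu^{n_1}*\nu_1$. By Cauchy–Schwarz,
$$\nu_2(B_\rho(y))^2\le\int\nu_1^{\otimes2}\{(z,z'):d(gz,gz')\le2\rho\}\,d\mu^{n_1}(g).$$
Pairs with $d(z,z')\le\rho_0$ contribute $O(e^{-c_1\ell})$. By Lemma 12 and (9), the other pairs contribute $O(\rho^\delta)$.

Put $\kappa=\min(c_1,\delta)/3$, and let $\varepsilon$ be given by (I1). For large $\ell$ we obtain $\nu_2(B_\rho(y))\le\rho^\kappa$ for all $y$ and all $\rho\in[e^{-\ell},e^{-\varepsilon\ell}]$.

*Conclusion.* By (I1) and (9), for all $n\ge n_0+n_1+2\ell$,
$$\mathcal W_\beta(\mu^n*\delta_x,m_X)\le e^{-\varepsilon\ell}+O(e^{-\varepsilon\delta\ell}).$$
Take $\ell=\lceil A_1\log R\rceil$ with $A_1$ a large constant. The right side is then at most $1/R$. Since $n_0+n_1+2\ell=O(Q)$ and $e^{C_0\ell}\le R^{O(1)}$, the theorem follows. ∎

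*Proof of Corollary 3.* (a) The set $W$ is empty or, by Theorem 2, finite. Define $R$ by
$$\log R=n/A-|x|-\log^+(1/d(x,W)).$$
If $R\ge2$, apply Theorem 1. Otherwise use $\mathcal W_\beta\le2\le4/R$.

(b) Put rapidly decreasing positive weights on a countable dense subset of $S$. This gives an admissible $\mu$ that satisfies (H) and has no finite orbit. The function $f=\max(0,r-d(\cdot,y))$ has $\|f\|_{C^{0,1}}\le2$ and $m_X(f)\gg(re^{-|y|})^{O(1)}$. By (a), $\int f\,d(\mu^n*\delta_x)>0$ in the stated range of $n$. Since $\mu^n*\delta_x$ is concentrated on $S^nx$, this set meets $B_r(y)$. ∎

## References

* [Ba] M. Babillot, *On the mixing property for hyperbolic systems*, Israel J. Math. 129 (2002).
* [BDL] U. Bader, B. Duchesne, J. Lécureux, *Almost algebraic actions of algebraic groups and applications to algebraic representations*, arXiv:1411.5327.
* [Be] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).
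* [BFMS] U. Bader, D. Fisher, N. Miller, M. Stover, *Arithmeticity, superrigidity, and totally geodesic submanifolds*, Ann. of Math. 193 (2021).
* [BFS] U. Bader, A. Furman, R. Sauer, *Integrable measure equivalence and rigidity of hyperbolic lattices*, Invent. Math. 194 (2013).
* [BG] E. Breuillard, T. Gelander, *On dense free subgroups of Lie groups*, J. Algebra 261 (2003); see also arXiv:2605.20568.
* [BH1] T. Bénard, W. He, *Multislicing and effective equidistribution for random walks on some homogeneous spaces*, arXiv:2409.03300.
* [BH2] T. Bénard, W. He, *Effective equidistribution of random walks on simple homogeneous spaces*, arXiv:2511.13512.
* [BQ1] Y. Benoist, J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011).
* [BQ2] Y. Benoist, J.-F. Quint, *Random walks on finite volume homogeneous spaces*, Invent. Math. 187 (2012).
* [Br] E. Breuillard, *A strong Tits alternative*, arXiv:0804.1395.
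* [BZ] T. Bénard, Z. Zhang, *Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime*, arXiv:2605.27008.
* [EM] A. Eskin, G. Margulis, *Recurrence properties of random walks on finite volume homogeneous manifolds*, in *Random Walks and Geometry*, de Gruyter, 2004.
* [GR] H. Garland, M. S. Raghunathan, *Fundamental domains for lattices in (R-)rank 1 semisimple Lie groups*, Ann. of Math. 92 (1970).
* [KK] W. Kim, C. Kogler, *Effective density of non-degenerate random walks on homogeneous spaces*, arXiv:2303.09499.
* [M] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
* [V] E. Vinberg, *Rings of definition of dense subgroups of semisimple linear groups*, Math. USSR Izv. 5 (1971).
* [W] D. Winter, *Mixing of frame flow for rank one locally symmetric spaces and measure classification*, arXiv:1403.2425.
* [Z] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
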